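\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newtheorem*{theorem_nonumber}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title{Whitney's Theorem for Signed-Graphic Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Whitney's 2-isomorphism theorem describes when two graphs have the same matroid. We prove a theorem of this kind for signed graphs whose matroid is 3-connected. Once two such signed graphs have been cut along the 2-vertex cuts they share, corresponding pieces either differ by switchings or arise from 2-isomorphic graphs by a bounded number of vertex identifications. The proof rests on a stability theorem for ordinary graphs: the rank functions of two graphs are within bounded distance if and only if one graph can be turned into the other by Whitney's operations and a bounded number of vertex splittings and identifications.
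\end{abstract}

\section{Introduction}

Whitney~\cite{Whitney} proved that two graphs have the same matroid exactly when they are related by reversings about two vertices and by regluings at single vertices. Much of the theory of graphic matroids depends on this control over their representations. For signed graphs, only some operations that preserve the matroid are known. Papalamprou and Pitsoulis~\cite{PP} list three, and use them together with Tutte's theory of bridges~\cite{Tutte} to decompose binary signed-graphic matroids along a cocircuit. In this work we ask how two signed graphs with the same matroid can differ at all. The answer involves two operations, defined in Section~\ref{sec_operations}. A \emph{line sum} glues two signed graphs at two vertices. A \emph{$c$-refolding} opens a signed graph into an ordinary graph by at most $c$ vertex splittings, applies Whitney's operations, and closes the graph again so that the same dependencies are created.

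\begin{theorem_nonumber}[Isomorphism]
There is an absolute constant $c$ with the following property. Let $\Sigma$ and $\Sigma'$ be signed graphs on the same edge set, with $M(\Sigma)$ 3-connected. Then $M(\Sigma)=M(\Sigma')$ if and only if $\Sigma$ and $\Sigma'$ are built by the same line sums from signed graphs $\Sigma_1,\ldots,\Sigma_n$ and $\Sigma_1',\ldots,\Sigma_n'$ such that, for each $i$:
\begin{itemize}
\item[(i)] $\Sigma_i'$ is obtained from $\Sigma_i$ by switchings, or
\item[(ii)] $\Sigma_i'$ is a $c$-refolding of $\Sigma_i$.
\end{itemize}
\end{theorem_nonumber}

\noindent
The constant we obtain is large, and we do not determine a minimal list of refoldings. The main ingredient is the following result on ordinary graphs, which needs no connectivity assumption.

\begin{theorem_nonumber}[Stability]
For every $k$ there is a number $g(k)$ with the following property. If $G$ and $G'$ are graphs on the same edge set $E$, and $|r_G(X)-r_{G'}(X)|\le k$ for all $X\subseteq E$, then $G'$ is obtained from $G$ by Whitney's operations and at most $g(k)$ vertex splittings and identifications.
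\end{theorem_nonumber}

\noindent
The converse is immediate, since a splitting or an identification changes each rank by at most one.

Earlier work on the isomorphism problem for signed graphs, and for the biased graphs of Zaslavsky~\cite{Zas82,Zas91}, treats particular classes. Slilaty~\cite{Slilaty} proved uniqueness for vertically 3-connected biased graphs with three vertex-disjoint unbalanced cycles, at most one of them a loop. Chen, DeVos, Funk and Pivotto~\cite{CDFP} determined the biased graphs whose matroid is graphic, and DeVos and Funk~\cite{DF} dealt with those having a balancing vertex once loops are removed. Lee~\cite{Lee} studied a further operation, the cylinder flip. The closest predecessor of the stability theorem is due to Shih~\cite{Shih}, who described the pairs of graphs in which one cycle space is a hyperplane of the other. The next case, in which two cycle spaces share a hyperplane, is the isomorphism problem for even-cycle matroids, and dually for even-cut matroids. Pivotto~\cite{Pivotto} and Guenin, Pivotto and Wollan~\cite{GPW} solved parts of it. The distance between subspaces that we use comes from the theory of perturbations of Geelen, Gerards and Whittle~\cite{GGW}. We know of no earlier result that covers all pairs of graphs at a given distance.

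Section~\ref{sec_prelim} contains the definitions and the known results that we need. The stability theorem is proved in Section~\ref{sec_stability}. Section~\ref{sec_iso} applies it to signed graphs, and ends with the isomorphism theorem, Theorem~\ref{th_main}.

\section{Preliminaries}\label{sec_prelim}

We follow Oxley~\cite{Oxley} for matroids and Zaslavsky~\cite{Zas82,Zas91} for signed graphs. We write $\lambda(X)=r(X)+r(E-X)-r(E)$, and $\spn{X}$ for the span of a set of vectors. The support of a subspace is the union of the supports of its vectors.

\subsection{Graphs}

Graphs may have loops and parallel edges. \emph{Splitting} a vertex is the reverse of identifying two vertices. \emph{Whitney's operations} are reversing (also called twisting) about two vertices, identifying two vertices in different components, and the reverse of the latter. Isolated vertices are ignored. Graphs related by these operations are \emph{2-isomorphic}.

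\begin{theorem}[Whitney~\cite{Whitney}]\label{th_whitney}
Two graphs on the same edge set have the same matroid if and only if they are 2-isomorphic.
\end{theorem}

Let $\mathbb F$ be a field. A \emph{weighted graph} is a graph $G=(V,E)$ together with a linear map $\partial:\mathbb F^E\to\mathbb F^V$ that sends each loop to zero, and each other edge $xy$ to a nonzero multiple of $y-x$. An oriented graph is a special case. For $P\subseteq E$, the \emph{cycle space} of $P$ is
\[
\cZ(P)=\{f\in\mathbb F^P:\partial f=0\}.
\]
It has dimension $|P|-r_G(P)$. Its nonzero vectors of minimal support, called \emph{elementary}, correspond to the cycles contained in $P$. Weighted graphs with the same cycle space are therefore 2-isomorphic.

\subsection{Signed Graphs and Their Matroids}

We replace negative loops by half-edges, which does not change the matroid. The word \emph{cycle} will not include half-edges. A signed graph is \emph{balanced} if it has neither a negative cycle nor a half-edge. A \emph{blocking set} of $\Sigma$ is a set of vertices meeting every negative cycle, and $\beta(\Sigma)$ is the least size of a blocking set.

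The matroid $M(\Sigma)$ is represented over $GF(3)$ by an \emph{incidence matrix}. Here a link $uv$ of sign $\sigma$ has the column $\pm(u-\sigma v)$, and a half-edge at $u$ has the column $\pm u$. Ternary representations are unique up to row operations and column scaling~\cite{Oxley}. Hence $M(\Sigma)=M(\Sigma')$ if and only if $\Sigma$ and $\Sigma'$ have incidence matrices with the same null space.

Suppose that $\Sigma$ and $\Sigma'$ are connected and unbalanced and have the same matroid $M$. We may then regard $M$ as one set of vectors, and the vertex sets of $\Sigma$ and $\Sigma'$ as two bases $J$ and $J'$ of its span. Their members, taken up to sign, are called \emph{joints}. If $J=J'$, then the two signed graphs differ by switchings.

A connected unbalanced subgraph spans the same subspace as its joints. A connected balanced subgraph, switched so that its edges are positive, spans the vectors on its vertices whose entries sum to zero. We will use three consequences of this description.

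\begin{proposition}\label{prop_basic}
Let $X$ be a set of edges of a signed graph $\Sigma$.
\begin{itemize}
\item[(i)] If $M(\Sigma)|X$ is connected and not graphic, then $\spn X$ is spanned by joints.
\item[(ii)] The intersection of $\spn X$ with a subspace spanned by joints is spanned by vectors with at most two nonzero entries.
\item[(iii)] If $X$ is balanced and shares at most two vertices with the other edges, then $\lambda(X)\le1$.
\end{itemize}
\end{proposition}

A negative cycle that is joined by two vertex-disjoint, possibly trivial, paths to two half-edges gives a $U_{2,4}$ minor. Contracting a half-edge or a negative cycle turns the links leaving it into half-edges. In particular, two disjoint negative cycles joined by two disjoint paths also give a $U_{2,4}$ minor.

Each half-edge counts as a block. The \emph{core} of a connected signed graph is the union of its unbalanced blocks and of the blocks lying between two of them. The remaining blocks are \emph{outer}. The next theorem is a consequence of Zaslavsky's description of the components of $M(\Sigma)$.

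\begin{theorem}[Zaslavsky~\cite{Zas91}]\label{th_core}
If $\Sigma$ is connected and $M(\Sigma)$ is not graphic, then the matroid of the core of $\Sigma$ is connected and not graphic.
\end{theorem}

Chen, DeVos, Funk and Pivotto showed that a biased graph representing a connected graphic matroid is balanced, or is a fat theta, a curling, a pinch, a 4-twisting or a consecutive odd-twisting. Each of these families is given by an explicit construction. In a 2-connected member, at most three of the vertices at which the construction glues its parts meet all unbalanced cycles. A 2-connected signed graph with a disconnected matroid is a necklace of balanced blocks, and has a blocking vertex~\cite{Zas91}. We need only the following consequence.

\begin{theorem}[Chen, DeVos, Funk and Pivotto~\cite{CDFP}]\label{th_cdfp}
If $\Sigma$ is a 2-connected signed graph without half-edges and $M(\Sigma)$ is graphic, then $\beta(\Sigma)\le3$.
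\end{theorem}

\subsection{Line Sums and Refoldings}\label{sec_operations}

A \emph{line} in a signed graph consists of two vertices, a half-edge at each, and a positive and a negative link between them. Suppose that $\Sigma_1$ and $\Sigma_2$, after switchings, have a line and nothing else in common. A \emph{line sum} of $\Sigma_1$ and $\Sigma_2$ is their union, with any chosen subset of the four common edges deleted. Before the deletion, its matroid is the generalized parallel connection of $M(\Sigma_1)$ and $M(\Sigma_2)$ across $U_{2,4}$. So the matroid of a line sum depends only on the matroids of the summands and on the deleted edges. Two line sums are \emph{the same} if they use the same four common edges and delete the same ones. They need not agree on which two of the four are half-edges.

Let $H$ be an oriented graph on $E(\Sigma)$. A \emph{folding} of $H$ onto $\Sigma$ is a map
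\[
p:V(H)\to\{0\}\cup\{\pm v: v\in V(\Sigma)\}
\]
such that the vectors $p(y)-p(x)$, for the edges $xy$ of $H$, are the columns of an incidence matrix of $\Sigma$. Thus a folding identifies vertices, possibly with a change of sign, and sends some vertices to $0$, which turns their edges into half-edges. Its \emph{order} is $|V(H)|-|V(\Sigma)|$. The null space of the incidence matrix contains the cycle space of $H$. We call the quotient the space of \emph{new dependencies}. Its dimension is at most the order.

We say that $\Sigma'$ is a \emph{$c$-refolding} of $\Sigma$ if the two are obtained, by foldings of order at most $c$, from oriented graphs with the same cycle space, and the two foldings create the same new dependencies. The last condition compares two spaces of dimension at most $c$. A refolding preserves the null space, and hence the matroid.

\section{Stability}\label{sec_stability}

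Throughout this section $G$ and $G'$ are weighted graphs on the same edge set $E$, and primes refer to $G'$. For $P\subseteq E$ let
\[
\Delta(P)=\partial\cZ'(P),\qquad \Delta'(P)=\partial'\cZ(P),\qquad d(P)=\dim\Delta(P)+\dim\Delta'(P).
\]
We omit $P$ when $P=E$. Then $d=\dim(\cZ+\cZ')-\dim(\cZ\cap\cZ')$, and we call $d$ the \emph{distance} of the pair. The spaces $\Delta(P)$ and $\Delta'(P)$ grow with $P$, and
\begin{equation}\label{eq_dim}
\dim\cZ'(P)-\dim\cZ(P)=\dim\Delta(P)-\dim\Delta'(P).
\end{equation}
The pair is \emph{reduced} if no vector of $\Delta$ or $\Delta'$ has exactly two nonzero entries. Its restriction to any set of edges is then also reduced.

The \emph{cost in $G$} of a partition $\mathcal P$ of $E$ is
\[
\dim\cZ-\sum_{P\in\mathcal P}\dim\cZ(P)=\sum_{P\in\mathcal P}r_G(P)-r_G(E).
\]
Its \emph{cost} is the larger of its costs in $G$ and in $G'$. Deleting edges does not increase the cost. Refining a part adds at most the cost of the partition of that part. By \eqref{eq_dim}, the costs in $G$ and in $G'$ of a partition into two parts differ by at most $d$.

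\begin{lemma}\label{lem_split}
If $\mathcal P$ has cost $m$ in $G$, then $m$ splittings turn $G$ into a weighted graph with cycle space $\bigoplus_{P\in\mathcal P}\cZ(P)$.
\end{lemma}
\begin{proof}
Start from the disjoint union of the subgraphs formed by the parts, and recover $G$ by identifying copies of the same vertex, two at a time. As long as possible, identify copies lying in different components. This leaves the cycle space unchanged. Each remaining identification lowers the rank by one, so exactly $m$ remain.
\end{proof}

\subsection{Linked Vertices}

Two distinct vertices $x,y$ of $G$ are \emph{linked} if there is $f\in\mathbb F^E$ such that $\partial f$ has support $\{x,y\}$ and $\partial'f$ has exactly two nonzero entries. In that case we may add to both graphs a new edge $e$ with $\partial e=\partial f$ and $\partial'e=\partial'f$. Each cycle space gains only the generator $e-f$, so $\Delta$ and $\Delta'$ do not change. Linked vertices of $G'$ are defined in the same way.

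Vertices that are not linked can be separated cheaply.

\begin{lemma}\label{lem_linked}
Let the pair be reduced, with $d\le k$ and $k\geq1$. If two vertices $x,y$ of $G$ are not linked, then there is a partition $\{P,Q\}$ of $E$ of cost at most $10k+5$ such that, in $G$, no edge of $P$ meets $y$ and no edge of $Q$ meets $x$.
\end{lemma}
\begin{proof}
An edge joining $x$ and $y$ could not be a loop of $G'$, as the pair is reduced, so it would link them. Hence $x$ and $y$ are not adjacent. By Menger's theorem it suffices to show that $G$ does not have $9k+6$ internally disjoint paths from $x$ to $y$. Indeed, a separating set of at most $9k+5$ vertices gives a partition of cost at most $9k+5$ in $G$, and so at most $10k+5$ in $G'$.

Suppose that such paths $R_i$ exist. Let $f_i\in\mathbb F^{R_i}$ satisfy $\partial f_i=y-x$, and put $b_i=\partial'f_i$ and $S_i=\supp b_i$. We have $b_i\neq0$ because the pair is reduced, and $|S_i|\ne2$ because $x$ and $y$ are not linked. The entries of $b_i$ sum to zero, so $|S_i|\geq3$. Moreover $b_i-b_j\in\Delta'$, so the vectors $b_i$ span a space of dimension at most $k+1$.

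As long as some vertex of $G'$ lies in at least one and at most seven of the sets $S_i$, discard the corresponding paths. Each round lowers the dimension of the span of the remaining $b_i$, so there are at most $k+1$ rounds. We are left with $t\ge 2k-1$ paths, and each vertex of $S=\bigcup S_i$ lies in at least eight of their sets $S_i$. Let $R$ be the union of these paths. Then $\dim\cZ(R)=t-1$.

Let $W_i=\partial'(\mathbb F^{R_i})\cap\mathbb F^{S_i}$. Every component of $R_i$ in $G'$ that meets $S_i$ contains at least two of its vertices. The dimension of $W_i$ is $|S_i|$ minus the number of these components. Hence $\dim W_i\ge|S_i|/2$, and so $\dim W_i\ge2$. Choose a subspace of $\mathbb F^{R_i}$ that $\partial'$ maps isomorphically onto $W_i$. The direct sum of these subspaces is mapped into $\mathbb F^S$, and $|S|\le\frac18\sum|S_i|\le\frac14\sum\dim W_i$. Therefore
\[
\dim\cZ'(R)\ \geq\ \sum\dim W_i-|S|\ \ge\ \tfrac34\sum\dim W_i\ \geq\ \tfrac32t .
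\]
By \eqref{eq_dim} we get $\frac32t\le t-1+k$, that is $t\le2k-2$, a contradiction.
\end{proof}

\subsection{Bridges}

The following theorem is the heart of the paper. Either a cheap separation lowers the distance, or we can add a small set $K$ of edges whose contraction gives the two graphs the same cycle space. In the second case the two graphs have the same bridges with respect to $K$, and differ only in where these are attached.

\begin{theorem}\label{th_reduced}
There is a function $f(k)=2^{O(k\log k)}$ with the following property. If $(G,G')$ is a reduced pair with $d\le k$, then at most $f(k)$ splittings in each of $G$ and $G'$ produce weighted graphs with the same cycle space.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem_split} it suffices to find a partition of $E$ of cost at most $f(k)$ such that $d(P)=0$ for every part $P$. We use induction on $k$. The case $d=0$ is trivial, so by symmetry we may assume that $\Delta'\ne0$. Let $X=\supp\Delta$ and $X'=\supp\Delta'$. We will add edges as described before Lemma~\ref{lem_linked}. This is harmless, since a partition of the enlarged edge set restricts to one of $E$.

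Call a partition \emph{useful} if it has at most four parts, cost at most $12k+5$, and $d(P)<d$ for each part $P$. If a useful partition exists, then induction gives the bound $4f(k-1)+12k+5$. We therefore assume that none arises below, and obtain the bound $2^{O(k\log k)}$ directly. The two bounds together prove the theorem.

\medskip\noindent{\bf Step 1: adding edges.}
Suppose that two vertices $x',y'\in X'$ are not linked, and apply Lemma~\ref{lem_linked} with the graphs interchanged. All vectors of $\Delta'(P)$ vanish at $y'$, and all vectors of $\Delta'(Q)$ vanish at $x'$. So $\{P,Q\}$ is useful. Thus any two vertices of $X'$ are linked, and we add an edge for each such pair. Let $K_0$ be the set of these edges. Let $Y$ consist of $X$ and the ends in $G$ of the edges of $K_0$.

Consider a set $R$ of edges that in $G$ misses some $y\in Y$. We claim that $R$ has a partition into at most two parts, each of distance less than $d$, at cost at most $k$. If $y\in X$, then $\Delta(R)\neq\Delta$, and one part suffices. Otherwise $y$ is an end of some $e\in K_0$, whose ends in $G'$ are $x',y'\in X'$. A path from $x'$ to $y'$ in $R$ would, together with $e$, give a vector $z\in\cZ'$ with $(\partial z)_y\ne0$. This is impossible since $y\notin X$. So we may divide $R$ into the component in $G'$ containing $x'$, which misses $y'$, and the rest, which misses $x'$. This has cost zero in $G'$, and the claim follows.

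By the claim and Lemma~\ref{lem_linked}, two vertices of $Y$ that are not linked give a useful partition. So any two vertices of $Y$ are linked. Add an edge for each pair of them not already joined by $K_0$. Let $K$ be the set of all added edges, including $K_0$, and let $Y'\supseteq X'$ be its vertex set in $G'$. From now on $E$ denotes the set of original edges, while $\cZ$ and $\cZ'$ refer to the enlarged graphs.

\medskip\noindent{\bf Step 2: $K$ is connected in both graphs.}
In $G$, any two vertices of $Y$ are joined by an edge of $K$. Let $e\in K-K_0$ and $e_0\in K_0$. There is a cycle of $G$ in $K$ of length at most four that contains both edges, and in which they are opposite if the length is four. Let $z\in\cZ$ be supported on this cycle, and let $R$ be the component in $G'$ of $\supp z$ that contains $e$.

Suppose that $R$ misses $X'$. Then $e_0\notin R$, so $R$ is a path in $G$. Since $\partial'z$ is supported on $X'$, the restriction of $z$ to $R$ lies in $\cZ'$. Its image under $\partial$ has two nonzero entries, a contradiction. Hence, in $G'$, every vertex of $Y'$ is joined to $X'$ by at most four edges of $K$. As $K_0$ is a complete graph on $X'$, the subgraph $K$ of $G'$ has a spanning tree of depth at most five.

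\medskip\noindent{\bf Step 3: contracting $K$.}
The cycle space of $G/K$ is
\[
N=\{z\in\mathbb F^{E}:\supp\partial z\subseteq Y\}.
\]
Any $z\in N$ extends along $K$ to a vector of $\cZ$, whose image under $\partial'$ is supported on $X'$. Thus $\supp\partial'z\subseteq Y'$. The same argument applies with the graphs interchanged, because $X\subseteq Y$ and $K$ is connected in $G'$. So $N$ is also the cycle space of $G'/K$.

An elementary vector $z$ of $N$ is supported on a cycle of $G/K$. In $G$ this is either a cycle or a path between two vertices of $Y$, so $\partial z$ has zero or two nonzero entries. The same holds for $\partial'z$. As the pair is reduced, either $\partial z$ and $\partial'z$ are both zero, and we call $z$ \emph{closed}, or both have two nonzero entries, and we call $z$ \emph{open}.

\medskip\noindent{\bf Step 4: $K$ is small.}
The space $\cZ$ is spanned by the closed vectors, the open vectors completed by one edge of $K$, and the cycles of length at most three in $K$. Hence $\Delta'$ is spanned by vectors with at most six nonzero entries, and $|X'|\le6k$. Likewise, by Step 2, $\cZ'$ is spanned by the closed vectors, the open vectors completed by at most ten edges of $K$, and cycles of length at most eleven in $K$. Hence $|X|\le22k$.

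Let $T$ be a spanning tree of $K_0$ in $G'$. If an end in $G$ of some $e\in K_0$ is not an end of an edge of $T$, then the fundamental cycle of $e$ shows that it lies in $X$. Therefore $|Y|\le34k$. Since $|Y'|-1=r_{G'}(K)\le r_G(K)+k$, we also have $|Y'|\le35k$.

\medskip\noindent{\bf Step 5: the bridges.}
Call the components of the matroid $M(G/K)=M(G'/K)$ \emph{bridges}. Then $N$ is the direct sum of its restrictions $N_D$ to the bridges $D$. We claim that $\partial$ and $\partial'$ have the same kernel on $N_D$.

This is clear from Step 3 if $D$ is a single edge. Otherwise $D$ is a block of $G/K$, and it stays connected when the contracted vertex is removed. So in $G$ it has a spanning tree in which all its vertices in $Y$ are leaves, and no edge of $D$ has both ends in $Y$. Every fundamental cycle of this tree meets $Y$ at most once, and hence supports a closed vector. Thus the kernel of $\partial$ on $N_D$ is spanned by the closed vectors in $N_D$. The same is true of $\partial'$, which proves the claim.

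It follows that
\[
\rho_D=\{(\partial z,\partial'z):z\in N_D\}\subseteq\mathbb F^Y\times\mathbb F^{Y'}
\]
is the graph of a linear bijection between two subspaces. It is spanned by at most $|Y|$ pairs $(\partial z,\partial'z)$ with $z$ open. Up to a scalar, such a pair is determined by its two supports, since otherwise $\Delta'$ would contain a vector with two nonzero entries. So there are at most $(|Y|^2|Y'|^2+1)^{|Y|}=2^{O(k\log k)}$ possibilities for $\rho_D$.

Partition $E$ by putting two bridges in the same part when they have the same space $\rho_D$. Let $P$ be a part, let $\rho_P$ be this space, and let $N_P$ be the sum of the corresponding spaces $N_D$. For every $z\in N_P$ we have $(\partial z,\partial'z)\in\rho_P$, so $\partial z=0$ if and only if $\partial'z=0$. Both $\cZ(P)$ and $\cZ'(P)$ lie in $N_P$, so they are equal and $d(P)=0$. Finally, $\cZ(E)$ and $\cZ'(E)$ lie in $N$. The cost is therefore at most
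\[
\sum_P\bigl(\dim N_P-\dim\cZ(P)\bigr)=\sum_P\dim\rho_P=2^{O(k\log k)}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor_distance}
If $d\le k$, then $G$ and $G'$ become 2-isomorphic after at most $k$ identifications in total, followed by at most $f(k)$ splittings in each.
\end{corollary}
\begin{proof}
Suppose that $\partial z$ has support $\{x,y\}$ for some $z\in\cZ'$. Identifying $x$ and $y$ in $G$ adds $z$ to $\cZ$, and so lowers $d$ by one. The same holds with the graphs interchanged. After at most $k$ such steps the pair is reduced, and Theorems~\ref{th_reduced} and~\ref{th_whitney} apply.
\end{proof}

If two signed graphs have the same even cycles, or two grafts have the same even cuts, then the underlying graphs have distance at most two over $GF(2)$. So Corollary~\ref{cor_distance} applies with $k=2$ to any two representations of an even-cycle or even-cut matroid.

\subsection{Rank Functions}

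It remains to pass from rank functions to cycle spaces. Call a square binary matrix \emph{patterned} if it is constant above the diagonal, constant on it, and constant below it. Ding, Oporowski, Oxley and Vertigan~\cite{DOOV} proved that, for every $n$, a binary matrix with sufficiently many distinct columns has an $n\times n$ submatrix which, after reordering its rows and columns, is patterned and not constant.

\begin{lemma}\label{lem_rank}
If $|r_G(X)-r_{G'}(X)|\le k$ for all $X\subseteq E$, then the distance of $G$ and $G'$ over $GF(2)$ is bounded by a function of $k$.
\end{lemma}
\begin{proof}
Let $T$ be a basis of $M(G)$, let $T_0$ be a maximal subset of $T$ independent in $M(G')$, and extend $T_0$ to a basis $T'$ of $M(G')$. Then $|T-T_0|\le k$ and $|T'-T_0|\le2k$. Take the binary standard representations of $M(G)$ and $M(G')$ with respect to $T$ and $T'$. Let $A$ and $A'$ be their submatrices with rows $T_0$ and columns $E-(T\cup T')$. We have $\rank A[I,L]=r_G((T-I)\cup L)-|T-I|$, and similarly for $A'$. Replacing $T$ and $T'$ by $T_0$ in these expressions raises them by at most $k$ and $2k$. Hence
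\begin{equation}\label{eq_sub}
|\rank A[I,L]-\rank A'[I,L]|\le3k\qquad\text{for all }I,L .
\end{equation}

Let $s=\rank(A+A')$. The combinations of the rows $T_0$ that give the same vector in both representations form a space of dimension at least $|T_0|-s-3k$. The row spaces are the orthogonal complements of the cycle spaces, so $d\le2s+9k$. It suffices to bound $s$.

Put $n=3k+3$. If $s$ is large enough, then by the result just quoted and Ramsey's theorem there are $5n$ rows and $5n$ columns on which $A$ and $A'$ are both patterned and $A+A'$ is not constant. Add the all-ones matrix to either of them, if necessary, so that both are zero below the diagonal. This changes ranks by at most one, and the two resulting matrices are different. Their entries above and on the diagonal are $(0,0)$, $(0,1)$, $(1,1)$ or $(1,0)$. Select the rows numbered $1,2,4$ modulo $5$ and the columns numbered $2,3,0$ modulo $5$. In the four cases, the selected submatrix has rank $0$, $n$, $2n$ and $3n$ respectively. So corresponding submatrices of $A$ and $A'$ have ranks differing by at least $n-2>3k$, contrary to \eqref{eq_sub}.
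\end{proof}

Lemma~\ref{lem_rank} and Corollary~\ref{cor_distance} give the stability theorem.

\begin{theorem}\label{th_stability}
For every $k$ there is a number $g(k)$ such that, if $|r_G(X)-r_{G'}(X)|\le k$ for all $X\subseteq E$, then $G'$ is obtained from $G$ by Whitney's operations and at most $g(k)$ splittings and identifications.
\end{theorem}

The case $k=1$ covers any two graphs that represent the same lifted-graphic matroid, whether or not this matroid is representable over a field.

\section{Isomorphism}\label{sec_iso}

We separate two cases. Signed graphs with small blocking sets are close to graphs, and Section~\ref{sec_stability} applies to them. Signed graphs without small blocking sets turn out to be determined by their matroid, except along line sums.

\subsection{Small Blocking Sets}

No connectivity is assumed in the next result.

\begin{theorem}\label{th_small}
If $M(\Sigma)=M(\Sigma')$ and $\beta(\Sigma),\beta(\Sigma')\le b$, then $\Sigma'$ is an $(f(2b)+b+1)$-refolding of $\Sigma$.
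\end{theorem}
\begin{proof}
Choose incidence matrices with the same null space $\mathcal N$. Let $S$ be a blocking set of $\Sigma$ of size at most $b$, and switch so that all links of $\Sigma-S$ are positive. Each column is then a difference of two members of
\[
V(\Sigma)\cup\{-s:s\in S\}\cup\{0\}.
\]
This defines an oriented graph $G$ on these vectors, with an injective folding $p$ onto $\Sigma$ of order at most $b+1$. On the vectors over $V(G)$ whose entries sum to zero, the linear extension of $p$ has a kernel of dimension $|S|$. So $\cZ$ has codimension at most $b$ in $\mathcal N$. Define $G'$ and $p'$ from $\Sigma'$ in the same way. Then $d\le2b$.

If $z\in\cZ'$ and $\partial z$ has support $\{x,y\}$, then $z\in\mathcal N$ gives $p(x)=p(y)$, contrary to injectivity. By symmetry the pair $(G,G')$ is reduced. Theorem~\ref{th_reduced} now gives oriented graphs $H$ and $H'$ with the same cycle space $\cZ_0$. Undoing the splittings and then applying $p$ or $p'$ gives foldings onto $\Sigma$ and $\Sigma'$ of order at most $f(2b)+b+1$. For both, the space of new dependencies is $\mathcal N/\cZ_0$.
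\end{proof}

\subsection{Common Joints}

In this subsection and in Lemma~\ref{lem_large}, $\Sigma$ and $\Sigma'$ are unbalanced signed graphs with the same 3-connected matroid $M$, which has at least four elements. Both are then connected and, ignoring half-edges, have no cut vertex. Their sets of joints are $J$ and $J'$. A subspace is \emph{common} if it is spanned by a subset of $J$ and also by a subset of $J'$. An intersection of common subspaces is common. By Proposition~\ref{prop_basic}(i), every connected non-graphic restriction of $M$ spans a common subspace.

\begin{lemma}\label{lem_two}
If $J$ and $J'$ have two joints in common, then $J=J'$.
\end{lemma}
\begin{proof}
Let $J_0=J\cap J'$, and add a new half-edge at each member of $J_0$ to both signed graphs. Their matroids remain equal. We use the same name for a joint and its half-edge.

Let $Q$ be a path in $\Sigma$ between $u,v\in J_0$. An \emph{ear} of $Q$ is either a path with exactly its two ends on $Q$, or a possibly trivial path leaving $Q$ and ending in a cycle or in a half-edge other than $u$ and $v$. The ear is \emph{negative} if its union with $Q$ is unbalanced. We claim that, if $Q$ has a negative ear, then the first vertex $a$ of $Q$ on the ear, starting from $u$, lies in $J_0$.

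Let $R$ consist of $Q$, the ear, $u$ and $v$. The restriction to $R$ is a connected matroid of nullity two, in which $u$ and $v$ are not in series. The set $Q_1$ of edges of $Q$ in series with $u$ is the subpath from $u$ to $a$, and
\begin{equation}\label{eq_joint}
\spn{a}=\spn{Q_1\cup\{u\}}\cap\spn{(Q-Q_1)\cup\{v\}} .
\end{equation}
In $\Sigma'$ the circuit $Q\cup\{u,v\}$ contains two half-edges, so $Q$ is again a path from $u$ to $v$. The subgraph $R$ of $\Sigma'$ is connected, has no vertex of degree one, and has two more edges than vertices. It therefore consists of $Q$, $u$, $v$ and an ear. This ear is negative, since $u$ and $v$ are not in series. So \eqref{eq_joint} also describes a joint of $\Sigma'$, which proves the claim.

Suppose that $J_0\ne J$, and let $C$ be a component of $\Sigma-J_0$. It has at least two neighbours in $J_0$. If it has three, then there are three paths from some $a\in C$ to $J_0$ that meet only at $a$. Two of them form $Q$, and the third, with the half-edge at its end, is a negative ear. This contradicts the claim.

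So $C$ has exactly two neighbours $u$ and $v$. Let $B$ be the set of edges meeting $C$. If $B$ were balanced, then by Proposition~\ref{prop_basic}(iii) there would be at most one other edge of $M$. As $\Sigma$ is unbalanced, this edge would exist and be a coloop. Hence $B$ is unbalanced. Take a spanning tree of $B$ in which $u$ and $v$ are leaves, and let $Q$ be its path from $u$ to $v$. Some edge of $B$ is a half-edge or closes a negative cycle with the tree. It gives a negative ear of $Q$ with an end in $C$. Applying the claim from $u$ or from $v$ gives a contradiction.
\end{proof}

\begin{corollary}\label{cor_cycles}
If $\Sigma$ has two vertex-disjoint negative cycles that span common subspaces, then $J=J'$.
\end{corollary}
\begin{proof}
Let $U_1$ and $U_2$ be these subspaces, and let $Q$ be a shortest path between the cycles, with ends $a_1\in U_1$ and $a_2\in U_2$. Then $\spn Q\cap(U_1\oplus U_2)$ is spanned by $a_1+a_2$ or by $a_1-a_2$. By Proposition~\ref{prop_basic}(ii), applied in $\Sigma'$, this vector has at most two nonzero entries with respect to $J'$. The vectors $a_1$ and $a_2$ have disjoint nonempty supports in $J'$, so both are joints of $\Sigma'$. Now apply Lemma~\ref{lem_two}.
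\end{proof}

\subsection{Large Blocking Sets}

A \emph{common cut} of $\Sigma$ and $\Sigma'$ is a partition $\{P,Q\}$ of the edges, with $r(P),r(Q)\ge3$, such that in each of the two signed graphs $P$ and $Q$ share exactly two vertices.

\begin{lemma}\label{lem_large}
If $\beta(\Sigma)\ge5$, then $J=J'$ or there is a common cut.
\end{lemma}
\begin{proof}
We distinguish two cases.

\medskip\noindent{\bf Case 1:} $M(\Sigma-v)$ is non-graphic for every vertex $v$.

By Theorem~\ref{th_core}, the core of each $\Sigma-v$ spans a common subspace. If no $\Sigma-v$ has an outer block, then each joint of $\Sigma$ spans an intersection of these subspaces, and $J=J'$.

Otherwise some $\Sigma-v$ has an outer end-block $B$, with cut vertex $c$. The edges of $\Sigma$ meeting $V(B)-\{c\}$ include no half-edge, and share only $v$ and $c$ with the other edges. By Proposition~\ref{prop_basic}(iii) they contain a negative cycle. As $\beta(\Sigma)>2$, there is also a negative cycle avoiding $v$ and $c$. It lies in the core of $\Sigma-v$, and so is disjoint from the first.

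Every negative cycle $D$ lies in the core of $\Sigma-w$ for each vertex $w$ outside $D$. So the span of $D$ is the intersection of the spans of these cores, and is common. By Corollary~\ref{cor_cycles}, $J=J'$.

\medskip\noindent{\bf Case 2:} $M(\Sigma-v)$ is graphic for some vertex $v$.

By Theorem~\ref{th_cdfp} and $\beta(\Sigma)\geq5$, at least two blocks of $\Sigma-v$ contain negative cycles. Let $B$ be such a block. Call a vertex $c$ of $B$ an \emph{exit} if some path of $\Sigma-v$, possibly trivial, joins $c$ to another unbalanced block and meets $B$ only in $c$. There is a minor of $\Sigma-v$ consisting of $B$ and a half-edge at each exit. If $B$ had two exits, or a negative cycle avoiding an exit, then its 2-connectivity would give a $U_{2,4}$ minor. So $B$ has a unique exit, which lies on all its negative cycles.

The exits and $v$ form a blocking set. Hence there are four such blocks $B_1,\ldots,B_4$ with distinct exits $c_1,\ldots,c_4$. These blocks are disjoint. Let $D_i$ be a negative cycle in $B_i$, and let $C_i$ be the component of $\Sigma-\{v,c_i\}$ containing $B_i-c_i$. Then $C_i$ meets no other unbalanced block of $\Sigma-v$, so the sets $C_i$ are disjoint. Each contains a neighbour of $v$. Any two cycles $D_j$ and $D_l$ are therefore joined by two disjoint paths: one through $C_j$, $v$ and $C_l$, and one from $c_j$ to $c_l$ in $\Sigma-v$.

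It follows that $\Sigma-C_i$ has a non-graphic matroid and that its core $Y_i$ contains $v$. By Theorem~\ref{th_core}, $\spn{Y_i}$ is common. Since $\Sigma$ has no cut vertex, the outer blocks of $\Sigma-C_i$ form a possibly empty chain from a vertex $u_i\ne v$ of $Y_i$ to $c_i$. Let $P_i$ be the set of edges outside $Y_i$. It is connected and unbalanced, and shares only $v$ and $u_i$ with $Y_i$. Both sets have rank at least three, and
\[
L_i=\spn{P_i}\cap\spn{Y_i}=\spn{v,u_i}.
\]

Suppose that some $L_i$ is common, say spanned by $w_1,w_2\in J'$. In $\Sigma'$ the set $Y_i$ is connected and unbalanced. Consider a component of $P_i$ in $\Sigma'$, and a vertex $w$ that it shares with $Y_i$. As $M$ is connected, the component is unbalanced or shares a second vertex with $Y_i$. In both cases some vector of $L_i$ has $w$ in its support, so $w\in\{w_1,w_2\}$. Hence $\{P_i,Y_i\}$ is a common cut.

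Suppose finally that no $L_i$ is common. The set $P_i$ contains paths of both signs from $v$ to $u_i$, obtained by passing around $D_i$ in either direction. It also contains $D_i$ together with a path to $u_i$ avoiding $v$. So each of the vectors $v+u_i$, $v-u_i$ and $u_i$ spans the intersection of $\spn{Y_i}$ with the span of a set of edges. By Proposition~\ref{prop_basic}(ii), each has at most two nonzero entries with respect to $J'$.

As $L_i$ is not spanned by two joints of $\Sigma'$, these three vectors form a positive triangle on three joints of $\Sigma'$. The fourth point $v$ of $L_i$ has all three joints in its support. Over $GF(3)$, the subspace $L_i$ then consists of the vectors on these three joints that are orthogonal to $v$. So $L_i$ does not depend on $i$, and all the $u_i$ are the same vertex $u$.

Now $P_1,\ldots,P_4$ meet one another only in $v$ and $u$. Each of $P_1\cup P_2$ and $P_3\cup P_4$ contains two disjoint negative cycles joined by two disjoint paths, one through $v$ and one through $u$. The cores of these two subgraphs span common subspaces whose intersection is $\spn{v,u}=L_1$. This contradiction completes the proof.
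\end{proof}

We can now prove the main result.

\begin{theorem}\label{th_main}
Let $c=f(8)+5$. Let $\Sigma$ and $\Sigma'$ be signed graphs on the same edge set, with $M(\Sigma)$ 3-connected. Then $M(\Sigma)=M(\Sigma')$ if and only if $\Sigma$ and $\Sigma'$ are built by the same line sums from signed graphs $\Sigma_1,\ldots,\Sigma_n$ and $\Sigma_1',\ldots,\Sigma_n'$ such that, for each $i$:
\begin{itemize}
\item[(i)] $\Sigma_i'$ is obtained from $\Sigma_i$ by switchings, or
\item[(ii)] $\Sigma_i'$ is a $c$-refolding of $\Sigma_i$.
\end{itemize}
\end{theorem}
\begin{proof}
Switchings and refoldings preserve the matroid, and the matroid of a line sum is determined by those of its summands. This proves the ``if'' part.

For the ``only if'' part, let $M=M(\Sigma)=M(\Sigma')$ and use induction on its rank. If $\beta(\Sigma)$ and $\beta(\Sigma')$ are both at most four, then Theorem~\ref{th_small} gives (ii) with $n=1$. So by symmetry assume that $\beta(\Sigma)\geq5$. Theorem~\ref{th_cdfp}, applied to $\Sigma$ without its half-edges, shows that $M$ is not graphic. Hence both signed graphs are unbalanced, and Lemma~\ref{lem_large} applies. If $J=J'$, then (i) holds with $n=1$.

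Otherwise there is a common cut $\{P,Q\}$. Since $M$ is 3-connected, $\spn P\cap\spn Q$ has dimension two. In each signed graph it is spanned by the two shared vertices. Let $L$ be the set of its four points, where a point already present in $M$ is identified with that element. In both signed graphs $L$ forms a line. Thus $\Sigma$ and $\Sigma'$ are obtained by the same line sum from their subgraphs on $P\cup L$ and $Q\cup L$, once the missing points of $L$ have been added.

The two signed graphs on $P\cup L$ have the same matroid, whose rank is smaller than that of $M$. This matroid is 3-connected. Indeed, one side of any 1- or 2-separation contains two points of $L$ and so spans $L$. Adding the remaining elements of $Q$ to that side gives a 1- or 2-separation of $M$ extended by $L$. This is impossible, since a simple extension of a 3-connected matroid within its span is 3-connected. The same holds for $Q\cup L$, and the result follows by induction.
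\end{proof}

Theorem~\ref{th_main} confines everything that is new for signed graphs to a bounded number of vertices in each summand. Away from these vertices, two representations differ only by switchings and by the operations Whitney found for graphs. It remains open to find the least admissible value of $c$, and to decide whether the bound in Corollary~\ref{cor_distance} can be made linear in $k$.

\end{document}
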